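\documentclass{amsart}
\usepackage{amssymb}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\A{\mathbb A}
\def\Qb{\overline{\mathbb Q}}\def\cL{\mathcal L}\def\cO{\mathcal O}
\def\cW{\mathcal W}\def\cA{\mathcal A}\def\<{\langle}\def\>{\rangle}
\def\Gal{\operatorname{Gal}}\def\Pic{\operatorname{Pic}}\def\AJ{\operatorname{AJ}}
\def\Griff{\operatorname{Griff}}\def\diag{\operatorname{diag}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}
\title{Independence of Heegner cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for each $n$, any $n$ Heegner cycles on a Kuga--Sato variety are linearly independent modulo algebraic equivalence, provided that their discriminants are large and no two of them are related by an isogeny of small degree. The same holds for their $p$-adic Abel--Jacobi images, for every prime $p\geq 5$ not dividing the level. This extends theorems of Buium--Poonen and Pila--Tsimerman from weight $2$ to all even weights. We deduce the higher weight analogue of Mazur's non-vanishing conjecture for Heegner classes, whether $p$ is split, inert or ramified.
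\end{abstract}
\maketitle

\section{Introduction}

Buium and Saha \cite{BS} showed that the differential modular forms $f^{\sharp}$ attached to newforms of weight $2$ extend from unramified points to certain ramified ones. The Diophantine interest of these forms comes from the work of Buium and Poonen \cite{BP}, who proved that a finite rank subgroup of a modular elliptic curve contains only finitely many Heegner points. The forms $f^{\sharp}$ give a $p$-adic proof of this for canonical lifts. Pila and Tsimerman \cite{PT} later described all linear relations of a given length among Heegner points, using N\'eron--Tate heights and real point counting.

In higher weight the points become algebraic cycles. Their height pairing is not known to be definite, and their $p$-adic Abel--Jacobi map is not known to be injective. We prove the analogues of both theorems by carrying the $p$-adic method to all CM points, including the supersingular ones and those of arbitrarily large ramification. No result of \cite{BS,BP,PT} is used in the proofs.

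\subsection{Review of notation and terminology}
We fix an integer $r\geq 1$, the weight $k=2r+2$, a prime $p\geq 5$, and an isomorphism $\C\simeq\C_p$. For $M\geq 3$ let $Y(M)$ be the open modular curve of full level $M$ over $\Z[1/M]$. A {\it component} always means a geometric connected component. Let $S(M)$ be the space of cusp forms of weight $k$ on $Y(M)$ over $\C_p$.

Let $W(M)$ be the Kuga--Sato variety, the standard smooth compactification of the $2r$-th fiber power of the universal elliptic curve. Let $\epsilon$ be Scholl's projector \cite{Scholl}. Then $\epsilon H^i(W(M))=0$ for $i\neq 2r+1$, and $S(M)$ is the last step of the Hodge filtration of $\epsilon H^{2r+1}_{dR}(W(M))$.

For a CM point $x\in Y(M)(\Qb)$ we write $E_x$ for its elliptic curve, $D(x)$ for the discriminant of $\operatorname{End}E_x$, and $K_x=\Q(\sqrt{D(x)})$. Let $\lambda_x$ be the endomorphism acting on invariant differentials by $\sqrt{D(x)}$, the root with positive imaginary part. With $\Gamma$ denoting graphs, the {\it Heegner cycle} of $x$ is
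$$Z_x:=\epsilon\,(\Gamma_{\lambda_x}-\Gamma_{-\lambda_x})^r.$$
It is supported on the fiber $(E_x\times E_x)^r$, has codimension $r+1$ in $W(M)$, and is homologically trivial. Let $\Griff(M)$ be the $\Q$-vector space of homologically trivial cycles of codimension $r+1$ on $W(M)_{\C}$ modulo algebraic equivalence.

If $p\nmid M$, a homologically trivial cycle $Z$ of this codimension over $\Qb_p$ has a crystalline \'etale Abel--Jacobi class. Its Bloch--Kato logarithm gives a linear form $\AJ_p(Z)$ on $S(M)$; cf. \cite[\S 3]{BDP}.

\subsection{Independent CM points}
Hecke operators produce linear relations among the Abel--Jacobi images of cycles attached to isogenous curves. Following \cite{PT}, we call CM points $x_1,\dots,x_n$ {\it $C$-independent} if $|D(x_i)|>C$ for all $i$ and there is no isogeny $E_{x_i}\to E_{x_l}$ of degree $\leq C$ with $i\neq l$. The fields $K_{x_i}$ may be equal or distinct. No Heegner hypothesis is imposed, and there is no condition on the conductors or on the splitting of $p$.

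\subsection{Main results}

\begin{theorem}\label{A}
Let $M\geq 3$ be prime to $p$ and let $n\geq 1$. There is a constant $C$ with the following property. Let $x_1,\dots,x_n$ be $C$-independent CM points of $Y(M)$, let $H=\Q(\mu_M)K_{x_1}\cdots K_{x_n}$, and let $f_1,\dots,f_n\in S(M)$. If the function
$$\sigma\mapsto\sum_{i=1}^n \AJ_p(\sigma Z_{x_i})(f_i)$$
is constant on $\Gal(\Qb/H)$, then each $f_i$ vanishes on the component containing $x_i$.
\end{theorem}

Cf. Theorem \ref{main}, which also allows all Hecke translates of such forms.

\begin{theorem}\label{B}
Let $M\geq 3$. For each $n$ there is a constant $C$ such that the Heegner cycles of any $n$ $C$-independent CM points are linearly independent in $\Griff(M)$. The number of CM points $x$ for which $Z_x$ lies in a given $\rho$-dimensional subspace of $\Griff(M)$ is finite, and is bounded in terms of $r$, $M$ and $\rho$.
\end{theorem}

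This is the higher weight form of the results of \cite{BP} and \cite[Corollaries 1.2--1.4]{PT} recalled above. It was known that Heegner cycles span an infinite dimensional subspace of the Griffiths group. This is due to Schoen \cite{Schoen} for $r=1$; for general $r$ see Lilienfeldt \cite{Li} and also Burungale \cite{Bu}. Those proofs use special families of cycles.

Our last result concerns Selmer groups. Let $f$ be a newform of weight $k$ on $\Gamma_0(N)$, with $p\nmid N$, and let $V_f$ be the self-dual twist of its $p$-adic Galois representation. Call an order $\cO$ in an imaginary quadratic field $K$ {\it admissible} if its conductor is prime to $N$ and every prime dividing $N$ splits in $K$. The cycles above a Heegner point of $X_0(N)$ with order $\cO$ give a class $z_{\cO}\in H^1_f(H_{\cO},V_f)$ over the ring class field $H_{\cO}$; cf. \cite{Ne}. The group $\Pic\cO=\Gal(H_{\cO}/K)$ acts on this Selmer group. A character of $\Pic\cO$ is {\it primitive} if it does not come from a larger order.

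\begin{theorem}\label{C}\

1) For each $n$ the following holds for all but finitely many admissible orders $\cO$, in all imaginary quadratic fields. If $A\in\Qb_p[\Pic\cO]$ has at most $n$ non-zero coefficients and $Az_{\cO}=0$, then $\chi(A)=0$ for every primitive $\chi$. In particular, if $\cO$ is maximal, any $n$ of the classes $\tau z_{\cO}$, $\tau\in\Pic\cO$, are linearly independent.

2) Fix $K$ in which the primes dividing $N$ split, and a finite set $T$ of primes not dividing $N$. Consider the pairs $(\cO,\chi)$ where $\cO\subset K$ has conductor supported in $T$ and $\chi$ is primitive. For all but finitely many of these, the $\chi$-component of $z_{\cO}$ is non-zero.
\end{theorem}

Assertion 2 is the analogue of Mazur's conjecture, proved in weight $2$ by Cornut and Vatsal \cite{Cor,Va}. In higher weight Howard \cite{Ho} proved unbounded growth of the span of the Heegner classes for $T=\{\ell\}$, $\ell\neq p$. Burungale \cite{Bu} and Castella--Hsieh \cite{CH} proved non-vanishing for almost all characters in the tower at one prime, assuming that $p$ splits in $K$. The lack of such a result in higher weight for $T=\{p\}$ with $p$ inert is pointed out in \cite{UK}. By assertion 1, the number of class group characters with non-zero Heegner class tends to infinity with the discriminant; for weight $2$ see \cite{BT}.

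Our constants are ineffective. We do not treat forms that are new at $p$.

\subsection{Summary of the method}
The numbers $\AJ_p(Z_x)(f)$ are values of the Coleman primitive $F_f$. In weight $2$ this primitive is the logarithm of the modular parameterization, and $f^{\sharp}$ arises from it by applying a polynomial in Frobenius. We show that a relation along a Galois orbit forces a relation among primitives along an analytic arc, and that functional transcendence forbids the latter. The arc is found in one of three ways.

\medskip
\begin{center}\small
\begin{tabular}{||l|l|l||}\hline\hline
$p$-part of the conductors & Galois elements & tool\\ \hline
large & wild inertia & overconvergence\\ \hline
bounded, $p$ split & Frobenius & Serre--Tate coordinates\\ \hline
bounded, $p$ not split & the whole group & $p$-adic point counting\\ \hline
\end{tabular}
\end{center}
\medskip

The use of Frobenius follows \cite{BP}. The study of linear independence in Serre--Tate coordinates goes back to Hida \cite{Hi}. The counting argument follows the strategy of Pila and Zannier \cite{PZ}. Since the $p$-adic Abel--Jacobi map has no period lattice, the coefficients of a relation are just parameters, and we never need to bound their height.

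\subsection{Plan of the paper}
Section 2 constructs the primitives and proves their overconvergence properties. Section 3 proves their independence along arcs. Section 4 treats the three cases above and proves Theorem \ref{A}. Section 5 deduces Theorems \ref{B} and \ref{C}.

\section{Primitives of cusp forms: definition and general properties}

\subsection{Review of the modular tower}
A point of $Y_{\infty}=\varprojlim Y(M)$ is a pair $x=(E,\alpha)$, where $E$ is an elliptic curve up to isogeny and $\alpha$ identifies $\A_f^2$ with its adelic Tate module. The lattice $\alpha(\widehat{\Z}^2)$ determines the curve $E_x$. The group $GL_2(\A_f)$ acts by $xg=(E,\alpha g)$, and this action commutes with the Galois action. We write $\deg g$ for the degree of the resulting cyclic isogeny between $E_x$ and $E_{xg}$. The components of $Y_{\infty}$ form a torsor under $\A_f^{\times}/\Q_{>0}$, on which $g$ acts through $\det g$. We freely lift points of $Y(M)$ to $Y_{\infty}$.

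Let $\mathcal H$ be the first de Rham cohomology of the universal curve and set
$$\cL=\operatorname{Sym}^{2r}\mathcal H\otimes(\det\mathcal H)^{-r}.$$
This bundle carries the Gauss--Manin connection $\nabla$ and a perfect horizontal pairing $\<\ ,\ \>$. We regard cusp forms as $\cL$-valued $1$-forms. The fiber $\cL_x$ depends only on $E$ up to isogeny, so $\cL_{xg}=\cL_x$. Thus $GL_2(\A_f)$ acts on sections of $\cL$ by $(gF)(x)=F(xg)$, and likewise on cusp forms.

A traceless endomorphism $\kappa$ of $\mathcal H_x$ is an element of $\operatorname{Sym}^2\mathcal H_x\otimes(\det\mathcal H_x)^{-1}$. We write $\kappa^r\in\cL_x$ for its $r$-th symmetric power. At a CM point we put $\kappa_x=\lambda_x/\sqrt{D(x)}$. Then $\kappa_{xg}=\kappa_x$.

We also recall the reciprocity law. If $x$ is a CM point with field $K$, then $\alpha$ embeds $\A_{K,f}^{\times}$ in $GL_2(\A_f)$. With a suitable normalization of the Artin map, $\sigma x=xt$ whenever $\sigma\in\Gal(\Qb/K)$ corresponds to the idele $t$.

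\subsection{Review of the ordinary locus \cite{K1,K2}}
Let $N\geq 3$ be prime to $p$. At any level we denote by $\Omega$ the locus $|j|\leq 1$ of good reduction. Let $e_1,e_2$ be the standard basis of $\Q_p^2$. Let $X_s\subset Y(Np^s)$ be the affinoid on which the reduction is good and ordinary and $e_1$ generates the canonical subgroup of order $p^s$. For small $v>0$ define $X_s(v)$ in the same way, but allow the Hasse invariant to have valuation $\leq v$. The $X_s(v)$ form a fundamental system of strict neighborhoods of $X_s$ in $\Omega$.

Let $X_{\infty}$ be the set of points of $Y_{\infty}$ lying over every $X_s$. It is preserved by the upper triangular subgroup of $GL_2(\Q_p)$, in particular by
$$n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \varpi=\begin{pmatrix}p^{-1}&0\\0&1\end{pmatrix}.$$
We have $n(b)\varpi=\varpi n(pb)$. The element $\varpi$ acts on each $X_s$; it is the quotient by the canonical subgroup, which lifts Frobenius.

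Call a section of $\cL$ {\it rigid} if it is rigid analytic on some $X_s$, and {\it overconvergent} if it is rigid analytic on some $X_s(v)$. Neither notion depends on $N$. Both are preserved by the upper triangular group.

We need three facts from Serre--Tate theory; for the second see also \cite{Howe}.

\medskip

(a) On an ordinary residue disc, with Serre--Tate parameter $q$, the bundle $\mathcal H$ has an integral basis $\omega,\eta$ with $\nabla\eta=0$ and $\nabla\omega=\eta\,dq/q$. Here $\omega$ spans the Hodge line and $\eta$ spans the unit root line. The endomorphism $\kappa$ which is $1$ on the first line and $-1$ on the second is rigid analytic on $X_0$. It equals $\kappa_x$ at ordinary CM points.

(b) Let $\xi\in X_{\infty}$. In $X_s$, the connected component through $\xi$ of the preimage of its residue disc is a disc $|Q-1|<1$, where $Q^{p^s}=q$. There is an isomorphism $\psi_{\xi}:\Q_p/p^s\Z_p\to\mu_{p^{\infty}}$ such that $\xi n(b)$ is the point of this disc with $Q=Q(\xi)\psi_{\xi}(b)$.

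(c) Call a CM point $y\in X_{\infty}$ {\it canonical} if $e_1$ and $e_2$ are eigenvectors of $K_y\otimes\Q_p$. Then $E_y$ is a canonical lift. If $\phi\in\Gal(\Qb_p/\Q_p)$ lifts Frobenius and fixes $\mu_{p^{\infty}}$, then $\phi y=y\varpi$. So the image of $y$ in $X_s$ is fixed by some $\varpi^j$, $j\geq1$. Near this image $\log q$ is a coordinate, and $\varpi^j$ multiplies it by an element of $p^j\Z_p^{\times}$.

\subsection{The primitives $F_f$}
The following is essentially known. The primitive is Coleman's \cite{Co}, and assertion 3 is the computation of \cite[\S 3]{BDP}. We give a proof that makes no assumption on the ramification or the reduction type of the point.

\begin{proposition}\label{prim}
Let $N\geq 3$ be prime to $p$. There is a linear, Galois equivariant map $f\mapsto F_f$ from $S(N)$ to locally analytic sections of $\cL$ on $\Omega\subset Y(N)$ such that:

1) $F_f$ is analytic on each residue disc and $\nabla F_f=f$.

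2) $P(\varpi)F_f$ is rigid, for some non-zero polynomial $P$.

3) For every CM point $x$ we have $\AJ_p(Z_x)(f)=c_r\sqrt{D(x)}^{\,r}\<F_f(x),\kappa_x^r\>$, where $c_r\neq 0$ depends only on $r$.
\end{proposition}

{\it Proof}. We may assume that $f$ is defined over a finite extension $L$ of $\Q_p$. Let $\Sigma\subset Y(N)(\cO_L)$ be a finite set whose reductions are distinct and form a set stable under the $p$-power Frobenius. Write $W=W(N)$, and let $W_{\Sigma}$ be the union of the fibers over $\Sigma$. In de Rham cohomology there is an exact sequence
\begin{equation}\label{ext}
0\to\bigoplus_{x\in\Sigma}\cL_x\to\epsilon H^{2r+1}(W,W_{\Sigma})(r)\to\epsilon H^{2r+1}(W)(r)\to 0.
\end{equation}
The pair $(W,W_{\Sigma})$ is smooth and proper over $\cO_L$. So (\ref{ext}) is also the corresponding sequence in the rigid cohomology of the special fiber. Its \'etale counterpart is crystalline and corresponds to (\ref{ext}) under the comparison theorem \cite{Fa}.

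The $p$-power Frobenius of $W\otimes\mathbb F_p$ induces an $L$-linear operator $\varphi$ on (\ref{ext}). Its eigenvalues have complex absolute value $1$ on the left term and $\sqrt p$ on the right term. Hence there is a unique $\varphi$-equivariant section $s_{\varphi}$, and it is also the unique section equivariant for any positive power of $\varphi$. The form $f$ has a unique lift $s_H(f)$ to the last step of the Hodge filtration. Define $F_f(x)\in\cL_x$ to be the $x$-component of $s_{\varphi}(f)-s_H(f)$. This does not depend on $L$ or on the other points of $\Sigma$, and it is Galois equivariant.

Now restrict $W$ to an open set $U$, which is either $Y(N)$ or, if $\Sigma$ is ordinary, the complement of a lift of the supersingular locus. The bundle $\cL$ has no non-zero algebraic horizontal section on $U$, hence no overconvergent one \cite{BC}. By the Leray spectral sequence the middle term of (\ref{ext}) maps to the space of pairs $(\beta,(t_x)_{x\in\Sigma})$ modulo the pairs $(\nabla G,G)$. Here $\beta$ is an overconvergent $\cL$-valued $1$-form on $U$, $t_x$ is a primitive of $\beta$ on the residue disc of $x$, and $G$ is an overconvergent section of $\cL$ on $U$. The left term of (\ref{ext}) injects as the pairs with $\beta=0$.

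The class $s_H(f)$ is represented by $f$ together with its primitives vanishing at the points $x$. The class $s_{\varphi}(f)$ is represented by a unique pair of the form $(f,(t_x))$. Therefore $F_f(x)=t_x(x)$. But $s_{\varphi}(f)$ depends only on the reduction of $\Sigma$. Letting $x$ vary in its disc, we get $F_f=t_x$ there. This proves 1, and extends $F_f$ to $\C_p$-points.

For 2 take $\Sigma$ ordinary, and let $P$ be the characteristic polynomial of $\varphi$ on the right term of (\ref{ext}). On pairs, $\varphi$ is induced by the overconvergent Frobenius lift $\varpi$. Since $P(\varphi)s_{\varphi}(f)=0$, there is $G$ with $\nabla G=P(\varpi)f$ and $G=P(\varpi)F_f$ on the discs of $\Sigma$. The first equation determines $G$ independently of $\Sigma$. So the second holds on all ordinary discs.

For 3, the Abel--Jacobi class of $Z_x$ is the pull back of the Gysin sequence dual to (\ref{ext}) along the class of $Z_x$ in its fiber \cite[\S 9]{Ja}. Its logarithm is $\eta_H-\eta_{\varphi}$, where $\eta_H$ and $\eta_{\varphi}$ are the Hodge and Frobenius lifts of that class. We have $\<\eta_H,s_H(f)\>=0$ by the filtration, and $\<\eta_{\varphi},s_{\varphi}(f)\>=0$ by weights. Hence $\AJ_p(Z_x)(f)$ is, up to sign, the pairing of $F_f(x)$ with the class of $Z_x$ in $\cL_x$. This class is a fixed non-zero multiple of $\lambda_x^r$.
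\qed

\subsection{Hecke translates}
Let $S^{\circ}\subset\bigcup_M S(M)$ be the span of the forms $e\cdot gf$. Here $f$ has level prime to $p$, $g\in GL_2(\Q_p)$, and $e$ is a function on some $Y(M)$ which is constant on components. The space $S^{\circ}$ is stable under $GL_2(\A_f)$. Put $S^{\circ}(M)=S^{\circ}\cap S(M)$.

\begin{proposition}\label{equiv}
The map $f\mapsto F_f$ extends uniquely to a linear map $h\mapsto F_h$ on $S^{\circ}$ such that $F_{gh}=gF_h$ and $F_{eh}=eF_h$ for all $g\in GL_2(\A_f)$ and all $e$ as above.
\end{proposition}

{\it Proof}. Let $f_j\in S(N_j)$ with $p\nmid N_j$, and let $g_j\in GL_2(\A_f)$. Suppose that $\sum g_jf_j$ vanishes on a component $Y$ of $Y(M)$, with $M$ sufficiently divisible. It is enough to show that $\sum F_{f_j}(xg_j)=0$ for $x\in Y\cap\Omega$. By linearity and continuity we may assume that everything is defined over a finite extension of $\Q_p$.

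Let $\mathbb L$ be the \'etale counterpart of $\cL$. Let $V(Y)$ be the parabolic part of $H^1_{et}(Y,\mathbb L)$, and let $V(Y,x)$ be its preimage in $H^1_{et}(Y,x;\mathbb L)$. Then $V(Y,x)$ is an extension of $V(Y)$ by $\mathbb L_x$. At level prime to $p$ this construction gives the \'etale counterpart of (\ref{ext}).

The extensions $V(Y(N_j),xg_j)$ add up to a crystalline extension of $\bigoplus V(Y(N_j))$ by $\mathbb L_x$. By functoriality this is the pull back of $V(Y,x)$ along $u=\sum g_j^*$. So it splits over $\ker u$. The de Rham comparison is compatible with the maps $g_j^*$, so $(f_j)$ lies in $D_{dR}(\ker u)$. A splitting of Galois representations respects both Frobenius and the filtration. Hence $s_{\varphi}$ and $s_H$ agree on $(f_j)$, as required.
\qed

\medskip

In particular $\nabla F_h=h$, and $F_h$ vanishes on every component on which $h$ does. For $h\in S^{\circ}$, and $x$ either a CM point or an ordinary point, we set
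$$\Phi_h(x):=\<F_h(x),\kappa_x^r\>.$$
Then $\Phi_{gh}(x)=\Phi_h(xg)$.

\subsection{Overconvergence}

\begin{lemma}\label{over}
Let $h\in S^{\circ}$ and $b\in\Q_p$.

1) For $s$ large, $v$ small and $x$ lying over $X_s(v)$, the points $x$ and $xn(b)$ lie in the same residue disc of $Y(N)$, and the identification $\cL_{xn(b)}=\cL_x$ is parallel transport.

2) The section $(n(b)-1)F_h$ is overconvergent.

3) The sections $\varpi^jF_h$, $j\geq 0$, span a finite dimensional space modulo rigid sections.
\end{lemma}

{\it Proof}. Choose $m\geq0$ with $p^mb\in\Z_p$. Then $x\varpi^m$ and $xn(b)\varpi^m$ have the same image in $Y(N)$. The isogenies from $E_x$ and from $E_{xn(b)}$ to this common curve both reduce to the $p^m$-Frobenius. So the quasi-isogeny between $E_x$ and $E_{xn(b)}$ reduces to an isomorphism respecting the level $N$ structures. Assertion 1 now follows from the functoriality of the Berthelot--Ogus isomorphism \cite{BO}.

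By the Iwasawa decomposition we may assume that $h=e\cdot n(\beta)\varpi^{\nu}f$ with $f\in S(N)$. Then
$$(n(b)-1)F_h=e\cdot n(\beta)\varpi^{\nu}(n(p^{\nu}b)-1)F_f,$$
so it suffices to prove 2 for $h=f$. Consider the tube of the diagonal in $\Omega\times\Omega$ at level $N$. Locally it is the product of an affinoid with an open disc, and parallel transport is analytic on it. By Proposition \ref{prim}, the section $(x,x')\mapsto F_f(x')-F_f(x)\in\cL_x$ is obtained by integrating $f$ along this disc. It is therefore rigid analytic on the whole tube. By 1, its pull back along $x\mapsto(x,xn(b))$ is $(n(b)-1)F_f$. This proves 2.

By 2 we have $F_h\equiv e\cdot\varpi^{\nu}F_f$ modulo rigid sections. The function $e$ has only finitely many translates, and $P(\varpi)F_f$ is rigid. This proves 3.
\qed

\section{Independence of primitives along arcs}

This section takes place over $\C$. We use the slash operator of weight $k$ for which scalar matrices act trivially. For $\gamma\in GL_2^+(\Q)$, the number $\deg\gamma$ is the determinant of a primitive integral multiple of $\gamma$.

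\subsection{Distant translates of cusp forms}

\begin{lemma}\label{decay}
Given $M$ and $n$ there is $c=c(M,n)$ with the following property. Suppose that $m\leq n$ and that $\gamma_1,\dots,\gamma_m\in GL_2^+(\Q)$ satisfy $\deg(\gamma_i\gamma_l^{-1})>c$ for $i\neq l$. Then the sum of the spaces $S_k(\Gamma(M))|\gamma_i$ is direct.
\end{lemma}

{\it Proof}. The Petersson product, divided by the volume, is invariant under $GL_2^+(\Q)$. So it suffices to show that $(h|\gamma,h')\to 0$ as $\deg\gamma\to\infty$, for $h,h'\in S_k(\Gamma(M))$. As $SL_2(\Z)$ acts unitarily on this space, we may take $\gamma$ diagonal. After conjugating by $\diag(M,1)$, newform theory reduces us to the products $(f|\diag(a,1),f'|\diag(b,1))$. Here $f,f'$ are fixed newforms, $(a,b)=1$, and $ab\to\infty$.

By Rankin--Selberg unfolding such a product is a constant times
$$(ab)^{-1/2}\operatorname{Res}_{s=1}\sum_{\nu\geq1}\lambda_f(b\nu)\overline{\lambda_{f'}(a\nu)}\,\nu^{-s},$$
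where $\lambda_f,\lambda_{f'}$ are the normalized Hecke eigenvalues. The residue is zero if $f\neq f'$. If $f=f'$, compare Euler factors with the case $a=b=1$. Deligne's bound shows that the residue is $O((ab)^{1/4})$.
\qed

\begin{remark}\label{noeigen}
Let $h\in S(M)$ and $g\in GL_2(\A_f)$. On a component of $Y_{\infty}$ the form $gh$ is given by $h'|\gamma$, with $h'\in S_k(\Gamma(M))$ and $\deg\gamma=\deg g$. So if $\deg g>c(M,2)$ and $gh=\mu h$ on that component, with $\mu\neq0$, then $h$ vanishes there.
\end{remark}

\subsection{Algebraic arcs}
Let $\mathbb K$ be the algebraic closure of $\C(t)$ in the field of Puiseux series. An {\it algebraic arc} is a non-constant point $x(t)\in Y(M)(\C[[t]])$ such that the slope of the Hodge line, in a horizontal basis of $\mathcal H$ along $x(t)$, lies in $\mathbb K$. A section of $\cL$ along $x(t)$ is {\it algebraic} if its coordinates in a horizontal basis lie in $\mathbb K$. With $\Psi_d$ the $d$-th modular polynomial, put
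$$\Delta_c(x_1,\dots,x_m)=\prod_{i<l}\ \prod_{d\leq c}\Psi_d(j(x_i),j(x_l)).$$

We use the following theorem of Pila \cite[Theorem 1.1]{Pi}. Let $\tau_1(t),\dots,\tau_m(t)$ be non-constant germs of algebraic functions with values in the upper half plane, no two of them related by an element of $GL_2^+(\Q)$. Then the $3m$ functions $j(\tau_i),j'(\tau_i),j''(\tau_i)$ are algebraically independent over $\mathbb K$.

\begin{proposition}\label{arcs}
Let $c=c(M,n)$. Let $x_1(t),\dots,x_m(t)$, $m\leq n$, be algebraic arcs such that $\Delta_c(x(t))$ is not identically zero. For each $i$ let $h_{ia}\in S(M)$ be finitely many forms which are linearly independent on the component of $x_i$. Let $G_{ia}$ be a primitive of $h_{ia}$ along $x_i(t)$, and let $w_{ia}$ be an algebraic section along $x_i(t)$. If
$$\sum_{i,a}\<G_{ia},w_{ia}\>\in\mathbb K,$$
then all $w_{ia}$ are zero.
\end{proposition}

{\it Proof}. Lift $x_i(t)$ to a formal arc $\tau_i(t)$ in the upper half plane. This is the slope of the Hodge line in a Betti basis. So it lies in $\mathbb K$, and in particular it converges. We regard $h_{ia}$ as an element of $S_k(\Gamma(M))$.

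\medskip

{\it Claim.} The function $1$ and the functions $h_{ia}^{(\nu)}(\tau_i)$, $\nu\geq 0$, are linearly independent over $\mathbb K$.

\medskip

Divide the $\tau_i$ into $GL_2^+(\Q)$-orbits. In a given orbit write $\tau_i=\gamma_i\tau$. Since $\Delta_c\neq0$, Lemma \ref{decay} shows that the forms $h_{ia}|\gamma_i$ belonging to this orbit are linearly independent. Their $\nu$-th derivatives are again independent, and are quasimodular of weight $k+2\nu$. Quasimodular forms of distinct weights are independent. So $1$ and all the $(h_{ia}|\gamma_i)^{(\nu)}(\tau)$ are linearly independent over $\C$.

These functions are algebraic over $\C(j(\tau),j'(\tau),j''(\tau))$. By Pila's theorem, $\mathbb K$ and the fields they generate for the various orbits are algebraically independent over $\C$. These fields are then linearly disjoint, because $\C$ is algebraically closed. Finally, the $h_{ia}^{(\nu)}(\tau_i)$ are obtained from the $(h_{ia}|\gamma_i)^{(\nu)}(\tau)$ by an invertible triangular substitution over $\mathbb K$. The Claim follows.

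Let $I_{ia}$ be a holomorphic function with $I_{ia}^{(2r+1)}=h_{ia}$. In a suitable horizontal basis the coordinates of $G_{ia}$ are the integrals $\int^{\tau_i}h_{ia}(\tau)\tau^{\nu}d\tau$, $0\leq\nu\leq 2r$. Modulo $\mathbb K$, they are related to the $I_{ia}^{(\nu)}(\tau_i)$, $0\leq\nu\leq2r$, by an invertible matrix over $\mathbb K$. So if some $w_{ia}$ is non-zero, there is a non-trivial $\mathbb K$-linear combination $R$ of the symbols $I_{ia}^{(\nu)}(\tau_i)$ whose value lies in $\mathbb K$.

Each differentiation in $t$ raises the largest $\nu$ occurring in $R$ by one. Hence $R,R',R'',\dots$ are linearly independent as formal combinations, and all their values lie in $\mathbb K$. Only finitely many symbols have $\nu\leq 2r$. So some non-trivial combination of $R,R',R'',\dots$ involves only symbols with $\nu\geq 2r+1$. This contradicts the Claim.
\qed

\section{Relations along Galois orbits of CM points}

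By Proposition \ref{prim}, Theorem \ref{A} is the case $p\nmid M$ of the following statement.

\begin{theorem}\label{main}
For all $M\geq3$ and $n\geq1$ there is a constant $C=C(M,n)$ with the following property. Let $x_1,\dots,x_n$ be $C$-independent CM points of $Y(M)$, let $H=\Q(\mu_M)K_{x_1}\cdots K_{x_n}$, and let $h_i\in S^{\circ}(M)$. Suppose that
\begin{equation}\label{rel}
\sigma\mapsto\sum_i\Phi_{h_i}(\sigma x_i)\quad\text{is constant on }\Gal(\Qb/H).
\end{equation}
Then each $h_i$ vanishes on the component of $x_i$.
\end{theorem}

The proof occupies the rest of this section. We may replace $M$ by a multiple, so let $M=Np^a$ with $N\geq3$ prime to $p$. If $h_i$ vanishes on the component of $x_i$, the $i$-th term of (\ref{rel}) is zero and we discard it. We assume that some terms remain, and we derive a contradiction for $C$ large. ``Bounded'' and ``fixed'' will mean in terms of $r,p,M,n$ only.

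\subsection{Highly ramified points}

\begin{proposition}\label{unip}
Let $M'=Np^{a'}$ and $c=c(M',n)$. Let $\cW\subset S^{\circ}(M')$ be a subspace such that $F_h$ is overconvergent for all $h\in\cW$. Let $u_1,\dots,u_m\in\Z_p$ be non-zero, with $m\leq n$. Then there are integers $s,s'$ and $v>0$ with the following property. Suppose that $x_1,\dots,x_m\in Y_{\infty}$ lie over $X_{s'}(v)$, that $\Delta_c(x)\neq 0$, and that
$$\sum_i\<F_{h_i}(x_in(bu_i)),w_i\>=0\quad\text{for all }b\in p^{-s}\Z,$$
where $h_i\in\cW$ and $0\neq w_i\in\cL_{x_i}$. Then each $h_i$ vanishes on the component of $x_i$.
\end{proposition}

{\it Proof}. We may fix the components of $Y(M')$ containing the $x_i$ and work above them. Let $\cW_i$ be the restriction of $\cW$ to the $i$-th one. For each $s$ choose $s'=s'(s)\geq a'$, increasing with $s$, and $v_s>0$ such that all the sections $n(bu_i)F_h$, with $b\in p^{-s}\Z$ and $h\in\cW$, are analytic on $X_{s'}(v_s)$. Let $\mathcal Z_s\subset X_{s'}(v_s)^m$ be the locus where the linear map
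\begin{equation}\label{map}
\bigoplus_i\cW_i\otimes\cL_{x_i}\to\operatorname{Maps}(p^{-s}\Z,\C_p),\qquad h\otimes w\mapsto\big(b\mapsto\<F_h(x_in(bu_i)),w\>\big)
\end{equation}
is not injective. It is a closed analytic subset, being defined by minors.

\medskip

{\it Claim.} For $s$ large, $\Delta_c$ vanishes on $\mathcal Z_s\cap X_{s'}^m$.

\medskip

The images of these sets in $X_{a'}^m$ form a decreasing sequence of closed analytic subsets. Affinoid algebras are noetherian, so the sequence stabilizes. A point of the stable image has a finite non-empty set of lifts to each $\mathcal Z_s\cap X_{s'}^m$. It therefore has a compatible system of lifts, given by a point $\xi\in X_{\infty}^m$. We must show that $\Delta_c(\xi)=0$.

At $\xi$ the kernels of (\ref{map}) form a decreasing sequence of non-zero finite dimensional spaces. Choose a non-zero element $\sum h_{ia}\otimes w_{ia}$ of their intersection, where $(h_{ia})_a$ is a basis of $\cW_i$.

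Fix an isomorphism $\psi:\Q_p/p^{a'}\Z_p\to\mu_{p^{\infty}}$. By (b) there are non-zero $u_i'\in\Z_p$ such that the points $\xi_i(z)\in X_{a'}$, $|z-1|<1$, defined by $Q=Q(\xi_i)z^{u_i'}$ satisfy $\xi_i(\psi(b))=\xi_in(bu_i)$. Extend $w_{ia}$ to the section $w_{ia}(z)$ along $\xi_i(z)$ which has constant coordinates in the basis of $\cL$ built from $\omega,\eta$. By (a) its horizontal coordinates are polynomials in $\log z$. So at roots of unity it is the parallel transport of $w_{ia}$. By Lemma \ref{over}, the function
$$z\mapsto\sum_{i,a}\<F_{h_{ia}}(\xi_i(z)),w_{ia}(z)\>$$
therefore vanishes on $\mu_{p^{\infty}}$.

This function is analytic and bounded on the open disc, because the $F_{h_{ia}}$ are rigid. For a non-zero bounded function, the sum of $v_p(z-1)$ over its zeros $z\neq1$ is finite. Hence our function is identically zero. Put $z=\exp t$. Then the $\xi_i(z)$ are algebraic arcs and the $w_{ia}(z)$ are algebraic sections. By Proposition \ref{arcs}, $\Delta_c$ vanishes along these arcs. In particular $\Delta_c(\xi)=0$, which proves the Claim.

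Fix $s$ as in the Claim. If an irreducible component of $\mathcal Z_s$ meets $X_{s'}^m$, then $\Delta_c$ vanishes on a non-empty affinoid subdomain of it, hence on all of it. On any other irreducible component, the product of the $m$ Hasse invariants has absolute value $<1$ everywhere. By the maximum principle such a component misses $X_{s'}(v)^m$ for $v$ small. There are finitely many components. So for $v$ small, $\Delta_c$ vanishes on $\mathcal Z_s\cap X_{s'}(v)^m$, and the Proposition follows.
\qed

\medskip

We return to (\ref{rel}). Let $m_i$ be the $p$-adic valuation of the conductor of $\operatorname{End}E_{x_i}$.

\begin{lemma}\label{step1}
If $C$ is large enough, the $m_i$ are bounded.
\end{lemma}

{\it Proof}. We first show that inertia acts through unipotent matrices. The field $H$ lies in a fixed finite extension $L_0$ of $\Q_p$. Let $\sigma$ belong to the wild inertia group of $L_0$. By the reciprocity law, and since $p\geq5$, we have $\sigma x_i=x_i\exp(y_i)$ with $y_i\in\cO_{K_{x_i}}\otimes\Z_p\subset M_2(\Q_p)$.

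Let $d_i\geq0$ be minimal such that $p^{d_i}y_i\in M_2(\Z_p)$, and put $d=\max d_i$. Then $d_i\leq m_i$. By local class field theory, the wild inertia group maps onto a subgroup of bounded index in the principal units of the completion of $K_{x_i}$. So we can choose $\sigma$ with $d\geq\max m_i-O(1)$. It remains to bound $d$.

If $d_i>0$, then $p^{d_i}y_i$ is non-zero and nilpotent modulo $p$, so it has a cyclic vector. Replace $(x_i,h_i)$ by $(x_ig,g^{-1}h_i)$ for a suitable $g\in GL_2(\Z_p)$. We may then assume that
\begin{equation}\label{matrix}
y_i=\begin{pmatrix}\operatorname{tr}y_i&p^{-d_i}\\-p^{d_i}\det y_i&0\end{pmatrix}.
\end{equation}
For all $i$ put $u_i=p^{d-d_i}$. Let $b\in p^{-s}\Z$ with $s<d$, and put $\beta=p^db$. Then
$$\exp(\beta y_i)\in1+\beta y_i+\beta^2(\Z_p+\Z_py_i),$$
so $\exp(\beta y_i)-n(bu_i)$ has entries in $p^{d-2s}\Z_p$. If $d>3s+a$, it follows that
$$\sigma^{\beta}x_i=x_in(bu_i)\quad\text{in }Y(M).$$
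By (\ref{rel}) the sum $\sum_i\<F_{h_i}(x_in(bu_i)),\kappa_{x_i}^r\>$ is then independent of $b\in p^{-s}\Z$.

Fix $a_0\geq a$ with $p^{2a_0}>c(M,2)$, and put $h_i'=(n(p^{-a_0}u_i)-1)h_i$. For $s\geq a_0$, comparing $b+p^{-a_0}$ with $b$ gives
\begin{equation}\label{diff}
\sum_i\<F_{h_i'}(x_in(bu_i)),\kappa_{x_i}^r\>=0\quad\text{for all }b\in p^{-s}\Z.
\end{equation}
The $h_i'$ lie in a fixed finite dimensional space $\cW$, whose primitives are overconvergent by Lemma \ref{over}. Let $J$ be the set of $i$ such that $h_i'$ is non-zero on the component of $Y_{\infty}$ through $x_i$. By Remark \ref{noeigen}, $J$ contains every $i$ with $d_i=d$. Also $h_i'=0$ if $d_i\leq d-2a_0$. So $J$ is non-empty, and there are boundedly many possibilities for $(u_i)_{i\in J}$.

Thus, for $d$ and $C$ large, (\ref{diff}) contradicts Proposition \ref{unip}, provided we check the following. Given $s'$ and $v$, the point $x_i$ lies over $X_{s'}(v)$ as soon as $d_i$ is large.

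A CM curve whose conductor has valuation $m\geq1$ is the quotient, by a subgroup of order $p$, of a curve $E'$ whose conductor has valuation $m-1$. This subgroup is not stable under $(\operatorname{End}E'\otimes\Z_p)^{\times}$, so it is not a canonical subgroup. By \cite[Theorem 3.10.7]{K1} and induction, the Hasse invariant of $E_{x_i}$ has valuation at most $p^{-m_i}\leq p^{-d_i}$.

For $d_i$ large, $E_{x_i}$ therefore has a canonical subgroup of order $p^{2s'}$. It is cyclic, and it is stable under the automorphism $1+p^{d_i}y_i$ of the $p$-divisible group. By (\ref{matrix}) this automorphism is $n(1)$ modulo $p^{2s'}$. So the subgroup has a generator $e_1+\mu e_2$ with $\mu^2\equiv0$ mod $p^{2s'}$. Hence $e_1$ generates the canonical subgroup of order $p^{s'}$.
\qed

\medskip

From now on the $m_i$ are bounded. If $p$ does not split in $K_{x_i}$, the stabilizer of $x_i\in Y(M)$ in $(K_{x_i}\otimes\Q_p)^{\times}$ has bounded index. Indeed it contains the units congruent to $1$ modulo $p^{m_i+a}$ and a fixed power of $p$. So there is a fixed finite Galois extension $L$ of $\Q_p$, containing $L_0$, over which all such $x_i$ and all their conjugates are rational.

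\subsection{Ordinary points}

\begin{proposition}\label{frob}
Let $M'=Np^s$ and $c=c(M',n)$. Let $\theta=\varpi^d$, where $d\geq1$ and $p^d\equiv1$ mod $N$. Let $\cW\subset S^{\circ}(M')$ be a subspace such that $F_h$ is rigid for all $h\in\cW$. Then there is a finite set $\Sigma\subset X_s$ with the following property. Let $y_1,\dots,y_m\in X_s$, $m\leq n$, be images of canonical CM points, with $\Delta_c(y)\neq0$. Suppose that
$$\sum_i\Phi_{h_i}(y_i\theta^{\nu})=0\quad\text{for all }\nu\geq0,$$
where $h_i\in\cW$ and some $h_i$ is non-zero on the component of $y_i$. Then some $y_l$ lies in $\Sigma$.
\end{proposition}

{\it Proof}. The map $\theta$ preserves the components of $Y(M')$. Fix the components containing the $y_i$, and let $\cW_i$ be the restrictions of $\cW$ to them. Inside these components, let $\mathcal Z\subset X_s^m$ be the set of points $x$ for which some non-zero $(h_i)\in\bigoplus\cW_i$ satisfies $\sum\Phi_{h_i}(x_i\theta^{\nu})=0$ for all $\nu$. Let $\mathcal Z'$ be the subset where this is possible with at least one $h_i$ equal to zero. The $\Phi_h$ are rigid analytic functions, so both sets are closed analytic.

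Passing to a minimal subset of the indices, we may assume that $y\notin\mathcal Z'$. We will show that $y$ is then an isolated point of $\mathcal Z$. This suffices, since $\mathcal Z$ has finitely many isolated points.

Suppose not, and take $x\in\mathcal Z\setminus\mathcal Z'$ close to $y$ and distinct from it. Let $(h_i)$ be a relation at $x$. Every $h_i$ is non-zero. Use $\log q$ as a coordinate near $y_i$, and let $t_i$ be the coordinate of $x_i$. Let $y_i(t)$ be the point with coordinate $t_it$. Write
$$\Phi_{h_i}(y_i(t))=\sum_{l\geq0}c_{il}t^l.$$
The $c_{il}$ are bounded if $x$ is close enough to $y$.

By (c), some power of $\theta$ fixes $y$ and multiplies the $i$-th coordinate by $p^j\mu_i$, with $j\geq1$ and $\mu_i\in\Z_p^{\times}$. The relation at $x$ gives
$$\sum_{l\geq0}p^{jl\nu}C_l(\nu)=0\quad\text{for all }\nu\geq0,\qquad\text{where }C_l(\nu)=\sum_ic_{il}\mu_i^{l\nu}.$$
Suppose that $l$ is minimal with $C_l$ not identically zero. Then $C_l(\nu)\to0$ as $\nu\to\infty$. On the other hand $C_l(\nu+(p-1)p^e)\to C_l(\nu)$ as $e\to\infty$. This is a contradiction, so all $C_l$ vanish.

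Taking $\nu=0$ we get $\sum_i\Phi_{h_i}(y_i(t))=0$ identically in $t$. The terms with $t_i=0$ are constant. For the others, of which there is at least one, $y_i(t)$ is an algebraic arc and $\kappa^r$ is a non-zero algebraic section along it, by (a). Since $\Delta_c(y)\neq0$, this contradicts Proposition \ref{arcs}.
\qed

\begin{lemma}\label{step2}
If $C$ is large enough, $p$ splits in none of the $K_{x_i}$.
\end{lemma}

{\it Proof}. Let $J$ be the set of $i$ such that $p$ splits in $K_{x_i}$, and suppose that $J$ is non-empty. For $i\in J$ there is $g_i\in GL_2(\Q_p)$ of bounded degree such that $y_i=x_ig_i$ is canonical. The forms $h_i'=g_i^{-1}h_i$ lie in $S^{\circ}(M_1)$ for a fixed level $M_1=Np^{a_1}$.

Put $d=[L:\Q_p]$ and $\theta=\varpi^d$. With $\phi$ as in (c), the element $\phi^d$ fixes $L$. So it fixes $H$ and the $x_i$ with $i\notin J$, and $p^d\equiv1$ mod $N$. By (\ref{rel}), the sum $\sum_{i\in J}\Phi_{h_i'}(y_i\theta^{\nu})$ is independent of $\nu$.

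By Lemma \ref{over} there is a fixed non-zero polynomial $R$ such that $R(\theta)F_h$ is rigid for all $h\in S^{\circ}(M_1)$. We may take $R(1)=0$. Then
$$\sum_{i\in J}\Phi_{R(\theta)h_i'}(y_i\theta^{\nu})=0\quad\text{for all }\nu\geq0.$$

The operator $\theta$ acts invertibly on the cusp forms on each component of the tower $(Y(Np^s))_s$. It has no eigenvector there, by Remark \ref{noeigen} applied to a high power of $\theta$. So $R(\theta)h_i'$ is non-zero on the component of $y_i$.

Now apply Proposition \ref{frob} with $\cW=R(\theta)S^{\circ}(M_1)$. The $g_i$ have bounded degree, so $\Delta_c(y)\neq0$ for $C$ large. Hence some $y_i$ lies over a fixed finite set. Then $|D(x_i)|$ is bounded, a contradiction.
\qed

\subsection{Supersingular points}
We use the $p$-adic Pila--Wilkie theorem of Cluckers, Comte and Loeser in its version for families \cite[\S 4.2]{CCL}. We need only the following case. Let $(\cA_y)$ be a subanalytic family of subsets of $\Q_p^m$, and let $\varepsilon>0$. Suppose that each $\cA_y$ meets every algebraic curve in a finite set. Then $\cA_y$ contains $O(B^{\varepsilon})$ points of $\Z^m\cap[-B,B]^m$, uniformly in $y$.

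\medskip

{\it End of the proof of Theorem \ref{main}}. By Lemmas \ref{step1} and \ref{step2}, all conjugates of the $x_i$ lie in the compact set of points of $Y(M)(L)$ with supersingular reduction. Enlarge $L$ so that all endomorphisms of these reductions are defined over its residue field.

Condition (\ref{rel}) is a system of linear equations over $L$ in the restrictions of the $h_i$ to the components of the $x_i$. So we may assume that the $h_i$ are defined over $L$. We again discard the terms that vanish, and we number the remaining ones from $1$ to $m\geq1$.

Cover the compact set by finitely many small $L$-analytic balls $U$. On each of them the reduction $\overline E$ is constant. The bundle $\mathcal H$ is identified with $\mathbf D=H^1_{cris}(\overline E)\otimes L$, horizontally and compatibly with endomorphisms \cite{BO}. The Hodge line defines a map $U\to\mathbb P(\mathbf D)$, which is \'etale by the Kodaira--Spencer isomorphism. We take $U$ so small that this map is an isomorphism onto a ball, and that it and all $F_h$, $h\in S^{\circ}(M)$, are given on $U$ by convergent power series.

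Let $\Lambda_U\simeq\Z^3$ be the lattice of traceless endomorphisms of $\overline E$. Its norm form is positive definite and is anisotropic over $\Q_p$. A CM point $x\in U$ gives a vector $\lambda_x\in\Lambda_U$ of norm $|D(x)|$. The Hodge line of $x$ is the $\sqrt{D(x)}$-eigenline of $\lambda_x$ on $\mathbf D$.

Fix balls $U_1,\dots,U_m$ and put $c=c(M,n)$. Take as parameters elements $\delta_i\in L^{\times}$ and $\beta\in L$, and forms $h_i\in S^{\circ}(M)$ defined over $L$ and non-zero on $U_i$. Let $\cA\subset\prod(\Lambda_{U_i}\otimes\Q_p)$ be the set of $(\lambda_i)$ such that:

\medskip

i) $\lambda_i^2=\delta_i^2$, and the $\delta_i$-eigenline of $\lambda_i$ is the Hodge line of a point $\xi_i\in U_i$;

ii) $\Delta_c(\xi)\neq0$ and $\sum_i\<F_{h_i}(\xi_i),(\lambda_i/\delta_i)^r\>=\beta$.

\medskip

\noindent Viewing $L$ as a vector space over $\Q_p$, we see that the sets $\cA$ form a subanalytic family.

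\medskip

{\it Claim.} Each $\cA$ meets every algebraic curve in a finite set.

\medskip

The set $\cA$ is bounded, since the norm forms are anisotropic. So infinitely many points of $\cA$ on a curve would accumulate at a $\Q_p$-point of its normalization. Let $t$ be an algebraic local parameter there. We obtain convergent algebraic power series $\lambda_i(t)$ over $\Q_p$, not all constant, whose values lie in $\cA$ along a sequence of non-zero $t\to0$. Their eigenlines define analytic germs $\xi_i(t)$ in $U_i$. The equation in ii) holds identically in $t$, and $\Delta_c(\xi(t))$ is not identically zero.

Suppose that $\xi_i(t)$ is constant. Then $\lambda_i(t)-\lambda_i(0)$ has a non-zero kernel on $\mathbf D$, so its norm is zero. By anisotropy $\lambda_i(t)$ is constant, and so is the $i$-th term in ii). Hence at least one $\xi_i(t)$ is non-constant. The non-constant ones are algebraic arcs, and the $(\lambda_i(t)/\delta_i)^r$ are non-zero algebraic sections along them. This contradicts Proposition \ref{arcs} and proves the Claim.

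Let $D=\max|D(x_i)|$. The degree of $H$ is bounded. So by Siegel's lower bound for class numbers, the orbit of $(x_1,\dots,x_m)$ under $\Gal(\Qb/H)$ has $\gg D^{1/3}$ elements. A fixed positive proportion of them lie in one product $\prod U_i$. By (\ref{rel}), and since we may assume $C\geq c$, they give distinct integral points of a single set $\cA$, with $\delta_i=\sqrt{D(x_i)}$. These points have coordinates $O(D^{1/2})$. By the Claim and the counting theorem, there are only $O(D^{1/4})$ of them. So $D$ is bounded, which contradicts $D>C$ for $C$ large.
\qed

\section{Applications to Griffiths groups and Selmer groups}

\subsection{Proof of Theorem \ref{B}}
Choose $p\geq5$ not dividing $M$. We first check that $\AJ_p$ vanishes on algebraically trivial cycles over $\Qb$. Such a cycle is a sum of cycles $\Gamma_*\mathfrak d$, where $\mathfrak d$ is a divisor of degree zero on a smooth projective curve $X$ and $\Gamma$ is a correspondence. The Kummer class of $\mathfrak d$ is the Bloch--Kato exponential of $\log\mathfrak d$. By functoriality,
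$$\AJ_p(\Gamma_*\mathfrak d)(f)=\<\log\mathfrak d,\Gamma^*f\>.$$
This is zero, because $\Gamma^*f\in\operatorname{Fil}^{r+1}H^1_{dR}(X)=0$.

Suppose now that $\sum a_iZ_{x_i}=0$ in $\Griff(M)$. By specialization this cycle is already algebraically trivial over $\Qb$, and hence so are all its conjugates. Since $M\geq3$ and $k\geq4$, we have $S_k(\Gamma(M))\neq0$. So there is $f\in S(M)$ which is non-zero on every component. If the $x_i$ are $C$-independent, Theorem \ref{A} with $f_i=a_if$ shows that all $a_i$ are zero.

For the second assertion take $n=\rho+1$. Only finitely many CM points have $|D(x)|\leq C$, and each point is related to boundedly many others by an isogeny of degree $\leq C$. So every sufficiently large set of CM points contains $\rho+1$ points which are $C$-independent. Their cycles do not lie in a subspace of dimension $\rho$.
\qed

\subsection{Proof of Theorem \ref{C}, assertion 1}
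Let $\pi\subset S^{\circ}$ be the irreducible representation of $GL_2(\A_f)$ generated by $f$. Lift the Heegner point to $x\in Y_{\infty}$, and embed $\A_{K,f}^{\times}$ in $GL_2(\A_f)$ accordingly. The stabilizer of $x$ is $K^{\times}$. For $\tau\in\Pic\cO$ choose an idele $t_{\tau}$ representing it. Write $A=\sum a_{\tau}\tau$. If $Az_{\cO}=0$, Proposition \ref{prim} gives
\begin{equation}\label{ring}
\sum_{\tau}a_{\tau}\Phi_f(\sigma(xt_{\tau}))=0\quad\text{for all }\sigma\in\Gal(\Qb/K).
\end{equation}

We group the points $xt_{\tau}$ into clusters. Put $c_0=1$. Given $c_j$, choose $M_j$ such that $gf\in S(M_j)$ whenever $\deg g\leq c_j^n$. Let $c_{j+1}$ be the maximum of $c_j$ and the constants $C(M_j,m)$, $m\leq n$, of Theorem \ref{main}. We assume that $|D(x)|>c_n$, which excludes finitely many orders.

Let $\mathcal G_j$ be the graph on the support of $A$ in which two vertices are joined if the corresponding curves have an isogeny of degree $\leq c_j$. For some $j<n$, the graphs $\mathcal G_j$ and $\mathcal G_{j+1}$ have the same connected components. Call these the clusters, and let $t_l$ be the idele of a chosen vertex of the $l$-th cluster. The points $xt_l$ are $c_{j+1}$-independent. For $\tau$ in the $l$-th cluster we can write $xt_{\tau}=xt_lg_{\tau}$ with $\deg g_{\tau}\leq c_j^n$. Then $t_{\tau}\in K^{\times}t_lg_{\tau}$. Summing over the $l$-th cluster, put
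$$h_l=\sum a_{\tau}g_{\tau}f\in\pi\cap S(M_j).$$

Equation (\ref{ring}) becomes $\sum_l\Phi_{h_l}(\sigma(xt_l))=0$. Apply Theorem \ref{main} to each conjugate of the tuple $(xt_l)$ over $K$. We find that $h_l$ vanishes on the components of all the points $\sigma(xt_l)$. These components form a coset of the kernel of the quadratic character $\eta_K$. So $h_l$ lies both in $\pi$ and in its twist by $\eta_K$. These two representations are not isomorphic: a prime ramified in $K$ does not divide $N$, so at that prime $\pi$ is unramified and its twist is ramified. Therefore $h_l=0$ for all $l$.

Let $\chi$ be a primitive character of $\Pic\cO$, viewed as a character of $\A_{K,f}^{\times}/K^{\times}$. There is a linear form $\Lambda$ on $\pi$ such that
$$\Lambda(th)=\chi(t)\Lambda(h)\quad(t\in\A_{K,f}^{\times},\ h\in\pi),\qquad\Lambda(f)\neq0.$$
It is the product of the local forms given by the test vector theorem of Gross and Prasad \cite[\S 2]{GP}. At $\ell\nmid N$ that theorem applies because $\pi_{\ell}$ is unramified and $M_2(\Z_{\ell})$ meets $K\otimes\Q_{\ell}$ in the order whose conductor is that of $\chi_{\ell}$. At $\ell\mid N$ it applies because $\ell$ splits, $\chi_{\ell}$ is unramified, and the Eichler order of level $N$ contains $\cO_K\otimes\Z_{\ell}$. Now
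$$\chi(A)\Lambda(f)=\sum_{\tau}a_{\tau}\Lambda(t_{\tau}f)=\sum_l\chi(t_l)\Lambda(h_l)=0,$$
so $\chi(A)=0$. If $\cO$ is maximal, every character is primitive, and hence $A=0$.
\qed

\subsection{Proof of Theorem \ref{C}, assertion 2}
Here ``bounded'' means independently of $(\cO,\chi)$. We first show that $\ker\chi$ has bounded order. For $\ell\in T$ the group $(\Z_{\ell}+\ell^2\cO_K\otimes\Z_{\ell})^{\times}/\Z_{\ell}^{\times}$ is isomorphic to $\Z_{\ell}$. Its image in $\Pic\cO$ is a cyclic $\ell$-group, on which $\chi$ is faithful because $\chi$ is primitive. So $\chi$ is faithful on the product of these images. This product has bounded index in $\Pic\cO$, which bounds $\ker\chi$. It also follows that the primes dividing the order of $\chi$ lie in a fixed finite set $T'$.

Let $F$ be the coefficient field of $V_f$, a finite extension of $\Q_p$. Let $A$ be the sum of the idempotents of the conjugates of $\chi$ over $F$:
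$$A=\frac{1}{|\Pic\cO|}\sum_{\tau}\operatorname{Tr}_{F(\chi)/F}(\chi(\tau)^{-1})\,\tau.$$
The cyclotomic character of $F$ has open image in $\prod_{\ell\in T'}\Z_{\ell}^{\times}$. Suppose that the order of a value $\zeta$ of $\chi$ is divisible by a sufficiently high power of some $\ell\in T'$. Then the conjugates of $\zeta$ over $F$ form a union of cosets of $\mu_{\ell}$, so $\zeta$ has trace zero. Thus $A$ is supported on those $\tau$ for which $\chi(\tau)$ has bounded order. Since $\ker\chi$ is bounded, $A$ has boundedly many non-zero coefficients.

We have $\chi(A)=1$. By assertion 1, $Az_{\cO}\neq0$ for all but finitely many pairs $(\cO,\chi)$. The components of $z_{\cO}$ at the conjugates of $\chi$ are permuted transitively by $\Gal(\Qb_p/F)$, acting on the coefficients. Their sum $Az_{\cO}$ is non-zero, so each of them is non-zero.
\qed

\end{document}
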